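# Superpolynomial lower bounds for adaptive tolerant testing of unateness and monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levi and Waingarten proved that adaptive tolerant unateness testing needs $\widetilde\Omega(n)$ queries. We prove that distinguishing functions $\varepsilon$-close to monotone from functions $(1+\gamma)\varepsilon$-far from unate needs $n^{\Omega(1/\sqrt\gamma)}$ adaptive queries. This gives arbitrarily large polynomial bounds for constant gaps, and a $2^{n^{\Omega(1)}}$ bound for inverse-polynomial gaps.

## 1. Introduction

A function $f:\{0,1\}^n\to\{0,1\}$ is *unate* if it is nondecreasing or nonincreasing in each variable. Let $d_{\rm mon}(f)$ and $d_{\rm un}(f)$ be its distances, under the uniform distribution, to the monotone and to the unate functions. Clearly $d_{\rm un}\le d_{\rm mon}$. An $(\varepsilon_0,\varepsilon_1)$-tolerant tester must accept at distance at most $\varepsilon_0$ and reject at distance more than $\varepsilon_1$, each with probability at least $2/3$.

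### Previous results

Levi and Waingarten [LW] proved three tolerant testing lower bounds, each for some constants $\varepsilon_0<\varepsilon_1$:

- $\widetilde\Omega(k^2)$ for non-adaptive $k$-junta testing;
- $\widetilde\Omega(n^{3/2})$ for non-adaptive unateness testing;
- $\widetilde\Omega(n)$ for adaptive unateness testing.

The two non-adaptive bounds have been superseded. Building on Pallavoor, Raskhodnikova and Waingarten [PRW], Chen, De, Li, Nadimpalli and Servedio [CDLNS] obtained $2^{\Omega(\sqrt k)}$ for juntas and $2^{\Omega(n^{1/4})}$ for unateness and monotonicity.

For adaptive testers, $\widetilde\Omega(n)$ has to my knowledge remained the best bound for unateness. For monotonicity, the best bound is the $n^{1/2-o(1)}$ inherited from standard testing [CCCPS]. For neither property had a tester with $\mathrm{poly}(n,1/(\varepsilon_1-\varepsilon_0))$ queries been ruled out. The best upper bound for constant gaps is $2^{\widetilde O(\sqrt n)}$; see [CDLNS].

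For juntas, Chen and Patel [CP] proved an adaptive bound of $k^{\Omega(\log(1/(\varepsilon_1-\varepsilon_0)))}$. Tal and Yuan [TY] extended it to further parameter ranges.

### The new result

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Let $n^{-c}\le\gamma\le c$ and $2^{-n/4}\le\varepsilon\le1/4$. Every adaptive randomized algorithm that distinguishes
$$d_{\rm mon}(f)\le\varepsilon\qquad\text{from}\qquad d_{\rm un}(f)>(1+\gamma)\varepsilon$$
with success probability $2/3$ makes at least $n^{c/\sqrt\gamma}$ queries.

A tolerant tester for either property solves this problem. Taking $\varepsilon=1/4$ gives the following.

**Corollary 2.** For adaptive two-sided tolerant testing of unateness, and likewise of monotonicity:

1. For every $D$ there are constants $0<\varepsilon_0<\varepsilon_1$ for which $\Omega(n^D)$ queries are necessary.
2. If $\varepsilon_0=1/4$ and $\varepsilon_1=1/4+o(1)$, then $n^{\omega(1)}$ queries are necessary.
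3. If $\varepsilon_0=1/4$ and $\varepsilon_1=1/4+n^{-a}$ for a constant $a>0$, then $2^{n^{\Omega(1)}}$ queries are necessary.

Item 1 is the adaptive theorem of [LW] with $\widetilde\Omega(n)$ replaced by any polynomial. Item 3 gives a $2^{n^{\Omega(1)}}$ separation between adaptive tolerant testing and standard testing. The exponent in Theorem 1 is polynomial in the inverse gap, whereas the known exponent for juntas is logarithmic. We do not prove a superpolynomial bound for one fixed constant gap.

### Plan of the proof

Let $V$ be a finite abelian group, and let $\Gamma=(a_1,\dots,a_N)$ be a list of its elements, with repetitions allowed. A *$\Gamma$-graph* is a bipartite graph $G$ on two copies $V_L,V_R$ of $V$ in which every edge has the form $\{u_L,(u+a_j)_R\}$. Let $\nu(G)$ be its maximum matching size divided by $|V|$. A *vertex query* returns all edges at a given vertex.

**Proposition 3 (reduction).** There are absolute constants $C\ge1$ and $\rho_0>0$ such that the following holds whenever $N\ge3$ is odd and $|V|\le2^N$. There are $n_1\le N^C$, $\rho\in[\rho_0,1/2]$, and a map $G\mapsto f_G$ from $\Gamma$-graphs to Boolean functions on $n_1$ variables, such that:

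- each value of $f_G$ can be computed with at most $n_1$ vertex queries;
- both $d_{\rm mon}(f_G)$ and $d_{\rm un}(f_G)$ are within $C/N$ of $\frac{1-\rho}{2}+\frac{\rho}{6}\nu(G)$.

**Proposition 4 (hard graphs).** Let $k\ge2$ and $t\ge\max(400,2k)$ be integers, and let $N=t^{22}$. There are a group $V$ with $|V|\le2^N$, a list $\Gamma$ of length $N$, a number $\nu_0\in[0,1]$, and two distributions on $\Gamma$-graphs, called *low* and *high*, such that:

- (a) a low graph has $\nu\le\nu_0$, and a high graph has $\nu\ge\nu_0+\frac1{8k(k+1)}$, each with probability at least $0.99$;
- (b) for any algorithm making at most $t^{k/2-22}$ vertex queries, the two acceptance probabilities differ by at most $0.03$.

Several ideas come from earlier work. The link between monotonicity and vertex covers is from [FLNRRS]. Uniquely satisfied terms of Talagrand's random DNF [T] are used in [BB, CWX, LW, CDLNS].

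Hiding long augmenting paths behind rare special edges is the idea of Behnezhad, Roghani and Rubinstein [BRR]. Their matching lower bound is for general graphs, so Proposition 3 does not apply to it. We build a different instance inside an abelian Cayley graph, and hide its cycles with a two-round Feistel network.

The proofs use only elementary probability, König's two theorems on bipartite graphs, and the symmetric chain decomposition of the cube.

## 2. Proof of Proposition 3

We first encode $G$ in a sparse subset of the two middle layers of a cube. We then amplify that subset to constant density. The notation introduced here is local to this section.

### 2.1 Realizing the edges of $G$ by bit flips

Let $H=\mathbb Z_{N^2}$, $b=N^6$ and $w=N^9$. Split $[w]$ into blocks $B_{j,\eta}$ of size $b$, one for each $j\in[N]$ and $\eta\in H$. For $x\in\{0,1\}^w$, let $x_{j,\eta}$ be the number of ones in $B_{j,\eta}$.

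For a vertex $u$ on either side of $G$, let $E(u)$ be the set of $j$ for which the edge of difference $a_j$ at $u$ is present. Define
$$\Phi(x)=\sum_{j,\eta}x_{j,\eta}\,a_j\in V,\qquad \chi_u(x)=\sum_{j\in E(u)}\sum_\eta x_{j,\eta}\,\eta\in H.$$

Let $\mathcal L$ and $\mathcal U$ be the layers of weight $(w-1)/2$ and $(w+1)/2$. They have the same size $L$. With $z=(z_0,z_1,z_2)$ ranging over $Z=V\times H^2$, put
$$P=\{(x,z):x\in\mathcal L,\ \chi_u(x)=z_1\text{ for }u=(z_0+\Phi(x))_L\},$$
$$Q=\{(y,z):y\in\mathcal U,\ \chi_v(y)=z_2\text{ for }v=(z_0+\Phi(y))_R\}.$$
We say that these points *represent* $u$ and $v$ respectively. Each vertex has exactly $L|H|$ representatives, so $|P|=|Q|=K:=|V|L|H|$.

Let $G'$ be the graph joining $(x,z)\in P$ to $(y,z)\in Q$ whenever $x<y$. Let $\mu$ be its maximum matching size.

**Lemma 5.** $|\mu/K-\nu(G)|=O(1/N)$.

*Proof.* For the upper bound on $\mu$, consider an edge of $G'$ that flips a bit in $B_{j,\eta}$. Its ends represent $u$ and $v=u+a_j$. If $uv$ is not an edge of $G$, then $j\notin E(v)$, and hence $z_2=\chi_v(y)=\chi_v(x)$.

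Given $x,z_0,z_1$, at most $N$ of the $N^2$ values of $z_2$ satisfy this equation for some $j$. So at most $K/N$ points cover all such edges. The representatives of a minimum vertex cover of $G$ cover the remaining edges. By König's theorem, $\mu\le(\nu(G)+1/N)K$.

For the lower bound, call $x\in\mathcal L$ *balanced* if $|x_{j,\eta}-b/2|\le b/(2N)$ for every block. For uniform $x\in\mathcal L$, each $x_{j,\eta}$ is hypergeometric and $\mathbb E(x_{j,\eta}-b/2)^2\le b/2$. The unbalanced fraction is therefore at most $N^3\cdot2N^2/b=2/N$.

Fix an edge $uv$ of $G$ and an index $j$ with $v=u+a_j$. Consider the edges of $G'$ between representatives of $u$ and $v$ that flip a bit in $\bigcup_\eta B_{j,\eta}$. Since $j\in E(u)\cap E(v)$:

- at a representative $(x,z)$ of $u$, these edges correspond exactly to the zeros of $x$ in the block with $\eta=z_2-\chi_v(x)$;
- at a representative $(y,z)$ of $v$, they correspond exactly to the ones of $y$ in the block with $\eta=\chi_u(y)-z_1$.

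Keep only the edges with $x$ balanced. At least $(1-2/N)(1-1/N)L|H|b/2$ edges remain, and the maximum degree is at most $(1+1/N)b/2+1$. König's edge-colouring theorem gives a matching of size $(1-O(1/N))L|H|$. Take the union of these matchings over a maximum matching of $G$. ∎

### 2.2 Forcing the orientation

Let $Z'$ be a set of $2|V||H|$ new indices. Encode $Z\sqcup Z'$ injectively in the middle layer of $\{0,1\}^{w'}$, where $w'$ is the least even number for which this is possible. Then $w'=O(N)$, and at least a quarter of that layer is used. With $d=w+w'$, define
$$\mathcal C=P\cup Q\cup\big((\mathcal L\cup\mathcal U)\times Z'\big)\subseteq\{0,1\}^d.$$
This set has $3K$ points in each of the two middle layers. Its density $\delta=6K/2^d$ does not depend on $G$, and $N^{-O(1)}\le\delta\le2/\sqrt d$.

Define $h:\mathcal C\to\{0,1\}$ to be $1$ on $P\cup(\mathcal U\times Z')$ and $0$ elsewhere.

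**Lemma 6.** Some monotone $h^*:\mathcal C\to\{0,1\}$ differs from $h$ at exactly $\mu$ points. Every unate function on $\{0,1\}^d$ differs from $h$ at $\mu$ or more points of $\mathcal C$.

*Proof.* Comparable points of $\mathcal C$ have the same index $z$. So the pairs on which $h$ violates monotonicity are exactly the edges of $G'$. Flipping $h$ on a minimum vertex cover of $G'$ gives $h^*$.

Let $g$ be unate. If $g$ is nondecreasing in each of the first $w$ variables, it differs from $h$ at an end of every edge of $G'$. Otherwise it is nonincreasing in some variable $i\le w$. It then differs from $h$ at an end of every pair $(x,z),(x+e_i,z)$ with $x\in\mathcal L$, $x_i=0$ and $z\in Z'$. These pairs are disjoint, and there are at least $(L/2)|Z'|=K\ge\mu$ of them. ∎

### 2.3 Amplifying the density

Let $A$ be the union of $\mathcal C$ and all strings of weight greater than $d/2$. Both $A$ and $A\setminus\mathcal C$ are closed upwards. The density of $A$ is $p=(1+\delta)/2$. Put $r=\lfloor p/\delta\rfloor\ge8$ and $R=r^2$.

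**Lemma 7.** There is a list of $r$-subsets of $[R]$ such that a $p$-biased random set $J\subseteq[R]$ contains exactly one entry of the list with probability $\Omega(1)$.

*Proof.* By Chebyshev's inequality, $s=|J|$ is within $r$ of $pR$ with probability at least $3/4$. A random $r$-set lies in $J$ with probability $\pi_s=\binom sr/\binom Rr$. In this range of $s$,
$$\pi_{s+1}/\pi_s=1+r/(s+1-r)\le1+4/r.$$
So all these values are within a factor $e^8$ of the largest one, $\pi^*$.

Choose $\ell=\lceil1/(2\pi^*)\rceil$ independent random $r$-sets. For $s$ in the range, exactly one lies in $J$ with probability $\ell\pi_s(1-\pi_s)^{\ell-1}\ge e^{-8}/4$. By averaging, some fixed list works. ∎

Call $X=(X_1,\dots,X_R)\in(\{0,1\}^d)^R$ *active* if both of the following hold:

- exactly one entry $T$ of the list has $X_i\in A$ for all $i\in T$;
- exactly one $i\in T$ has $X_i\in\mathcal C$.

Denote this index by $i(X)$, and let $\rho=\Pr[X\text{ is active}]$. Given the first condition, the second has probability $r(\delta/p)(1-\delta/p)^{r-1}\in[1/(2e),1/2]$. Thus $\rho_0\le\rho\le1/2$ for an absolute constant $\rho_0>0$, and $\rho$ does not depend on $G$.

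With $Y\in\{0,1\}^{N^2}$, define
$$f_G(X,Y)=\begin{cases}h(X_{i(X)})&\text{if $X$ is active},\\ \operatorname{parity}(Y)&\text{otherwise}.\end{cases}$$
This function has $n_1=Rd+N^2=N^{O(1)}$ variables. Membership in $\mathcal C$ can be decided with one vertex query, so $R$ queries suffice to evaluate $f_G$.

Whether $X$ is active with $i(X)=i$ does not change when $X_i$ moves within $\mathcal C$. Hence, given this event and all the other blocks, $X_i$ is uniform on $\mathcal C$.

*Upper bound on $d_{\rm mon}$.* Suppose $X\le X'$ are both active. They have the same $T$, because $A$ is closed upwards. They have the same index $i(X)$, because $A\setminus\mathcal C$ is closed upwards. So $h^*(X_{i(X)})$ is monotone on the active points, and it extends to a monotone function of $X$. The distance from this extension to $f_G$ is exactly
$$\frac{1-\rho}{2}+\frac{\rho\mu}{6K}.$$

*Lower bound on $d_{\rm un}$.* Let $g$ be unate. Its restrictions are unate, so by Lemma 6 it differs from $f_G$ on at least a $\mu/(6K)$ fraction of the inputs with $X$ active.

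Now fix an inactive $X$. Negate variables of $Y$ so that $g(X,\cdot)$ becomes monotone. This at most complements the parity. Partition $\{0,1\}^{N^2}$ into at most $2^{N^2}/N$ symmetric chains. On a chain of $\ell$ points, parity alternates while $g$ changes at most once, so they differ at least $\ell/2-1$ times. The error for this $X$ is therefore at least $1/2-1/N$.

These two bounds and Lemma 5 prove Proposition 3. ∎

## 3. The hard graphs

Fix $k$ and $t$ as in Proposition 4. Put $m=t^{20}$ and $W=t^4$.

We build a network in which each vertex has a hidden level in the sequence
$$1,2,\dots,k,-k,\dots,-2,-1.$$
Sources have level $1$ and sinks have level $-1$. Edges in secret directions join consecutive levels. In the low distribution, the step from $k$ to $-k$ is missing. To find the step out of level $i$, an algorithm must first locate level $i$ in many other places, so the cost multiplies from level to level.

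### 3.1 Tags

A random *tag* is a pair of functions $(\kappa,\beta)$ on $\{0,1\}^m$, generated as follows. All choices are uniform and independent.

- Choose $c_1,\dots,c_t\in\{\pm1\}^m$ and $\theta_1,\dots,\theta_t\in\{0,\dots,W-1\}$. The *cell* of $x$ is
$$\big(\lfloor(\langle c_s,x\rangle+\theta_s)/W\rfloor\big)_{s\le t}\in\{-m,\dots,m\}^t.$$
- Choose a permutation of $\{-m,\dots,m\}^t$. The *name* $\kappa(x)$ is the image of the cell of $x$.
- Choose a *secret direction* $\alpha\in[m]$, and a bit $r_\kappa$ for each name. Set $\beta(x)=x_\alpha\oplus r_{\kappa(x)}$.

A point is a *boundary point* if one of its neighbours has a different name. A *twist* is a pair of points with equal $\kappa$ and different $\beta$.

**Lemma 8.**

1. A fixed point is a boundary point with probability at most $2/t^3$.
2. Two fixed distinct points have different names with probability at least $1/(2t^4)$.
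3. If an adaptive algorithm evaluates the tag at $t$ or fewer points, these points contain a twist with probability at most $t^{-6}$.

*Proof.* (1) A boundary point has $\langle c_s,x\rangle+\theta_s\equiv0$ or $-1\pmod W$ for some $s$. This has probability at most $2t/W$.

(2) We have $\langle c_1,x-y\rangle\ne0$ with probability at least $1/2$. The shift $\theta_1$ then separates the two points with probability at least $1/W$.

(3) Let $\mathcal E$ be the event that two queried points share a cell and differ in coordinate $\alpha$. Compare the true oracle with the modified oracle $x\mapsto(\kappa(x),r_{\kappa(x)})$. Until $\mathcal E$ occurs, both return a fresh uniform bit in a new cell and repeat that bit in an old cell. So $\mathcal E$ has the same probability under both oracles, and we use the modified one.

Now $\alpha$ is independent of the queries. Pairs at Hamming distance less than $t^{12}$ contribute at most $\binom t2t^{12}/m\le t^{-6}/2$ to $\Pr[\mathcal E]$.

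Consider a fixed pair $x,y$ at distance $d\ge t^{12}$. The sum $\langle c_s,x-y\rangle$ has at most $W$ possible values in $(-W,W)$, each of probability at most $d^{-1/2}$. So the pair shares a cell with probability at most $(W/\sqrt d)^t\le t^{-2t}$.

The modified oracle's answers can be generated from independent coins and the pattern of equalities among the queried cells. Fix all coins. The algorithm becomes a decision tree whose $j$th query has at most $j$ outcomes. At most $t!\,t^2$ pairs of queries lie on a common branch. By a union bound, distant pairs contribute at most $t^{2-t}\le t^{-6}/2$. ∎

### 3.2 Pieces

Let $\Lambda=\{\pm1,\dots,\pm k\}$ be the set of *levels*, and call $|\lambda|$ the *depth* of $\lambda$. Let $\mathrm{Sym}_i$ be the group of permutations of $\Lambda$ that fix every level of depth less than $i$. Permutations compose from right to left.

For $i<k$, let $s_i$ exchange $i$ with $i+1$, and $-i$ with $-(i+1)$. The two distributions differ only in $s_k$:
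$$s_k=(k\ \ {-k})\ \text{ in the high case},\qquad s_k=\mathrm{id}\ \text{ in the low case}.$$
For $e\in\{0,1\}$, let $I_e=\{i\in[k]:i\equiv e\bmod2\}$. The involutions $s_i$ with $i\in I_e$ have disjoint supports.

A *piece of type $e$* is a random map $g:\{0,1\}^m\to\mathrm{Sym}_1$. Its arguments are called *ports*. It is built from the following independent choices:

- a tag $(\kappa_i,\beta_i)$, with secret direction $\alpha_i$, for each $i\in I_e$;
- a uniform $h_0\in\mathrm{Sym}_1$;
- for each $i\in I_e$, a uniformly random function $h_i$ from tuples of names to $\mathrm{Sym}_i$.

Write $\kappa_{\le i}=(\kappa_j)_{j\in I_e,\,j\le i}$. With factors in increasing order of $i$ from left to right, set
$$g(x)=\phi(x)\sigma(x),\qquad \phi(x)=h_0\prod_{i\in I_e}h_i(\kappa_{\le i}(x)),\qquad \sigma(x)=\prod_{i\in I_e}s_i^{\beta_i(x)}.$$

A port is *bad* if it is a boundary point of one of the piece's tags. If $x$ is not bad and $y=x\oplus e_j$, then $\phi(y)=\phi(x)$, and so
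$$g(y)^{-1}g(x)=\prod_{i\in I_e:\ \alpha_i=j}s_i.\tag{1}$$

### 3.3 The network

Let $Z=\mathbb Z_m^k$. For each $p=(e,u,v)\in\{0,1\}\times Z^2$, take an independent piece $g_p$ of type $e$. Also take independent uniformly random functions $\omega_0,\omega_1:\{0,1\}^m\times Z\to Z$.

Each triple $(x,u,v)\in\{0,1\}^m\times Z^2$ is a *link*. It joins the ports $x$ of the two pieces
$$p_0=(0,\ u+\omega_0(x,v),\ v),\qquad p_1=(1,\ u,\ v+\omega_1(x,u)).$$
Every port of every piece lies on exactly one link. The number of links is $M=2^m|Z|^2$.

Identify $\Lambda$ with $\mathbb Z_{2k}$ in any way, and let
$$V=\mathbb Z_{2k+2}\times\mathbb Z_2^m\times Z^2\times\mathbb Z_{2k}.$$
Thus $|V|=4k(k+1)M$. For $z\in Z$, let $z_{\le j}$ keep the first $j$ coordinates and set the others to zero, and let $z_{>j}=z-z_{\le j}$.

For each link $(x,u,v)$ and level $\lambda$, the network contains a path, called a *wire of level $\lambda$*. Its vertices, in order, are
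$$\big(j,\ x,\ u+\omega_0(x,v)_{>j},\ v,\ g_{p_0}(x)\lambda\big),\qquad j=0,\dots,k,$$
$$\big(k+1+j,\ x,\ u,\ v+\omega_1(x,u)_{\le j},\ g_{p_1}(x)\lambda\big),\qquad j=0,\dots,k.$$
The wires partition $V$, so each vertex has a level.

An end of a wire is specified by a piece $p$, a port $x$ and a last coordinate $s$. We write it as $(p,x,s)$. Its level is $g_p(x)^{-1}s$. The network also contains all *cube edges* $\{(p,x,s),(p,x\oplus e_j,s)\}$.

Let $S$ and $T$ be the sets of wire ends in type-1 pieces having level $1$ and $-1$ respectively. Each has size $M$. Define the bipartite graph $G$ by joining $a_L$ to $b_R$ exactly when
$$a\notin T,\qquad b\notin S,\qquad\text{and $a,b$ are equal or adjacent in the network.}$$
The difference $b-a$ lies in a fixed set of at most $1+m+4km+4k\le t^{22}$ elements, which we list as $\Gamma$. Also $\log_2|V|\le t^{22}$.

### 3.4 Proof of Proposition 4(a)

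Let $B$ be the total number of bad ports. Lemma 8(1) gives $\mathbb EB\le2kM/t^3$. Since $16k^2/t^3\le0.01$, we have $B\le M/(8k)$ with probability at least $0.99$. Assume this holds.

*Low case.* Let $U$ be the set of vertices of positive level. Every $s_i$ preserves signs. By (1), a vertex of $U$ with a neighbour outside $U$ must be a wire end at a bad port. So the set $U'$ of such vertices has size at most $kB\le M/4$. The set
$$(U\setminus S)_R\ \cup\ \big(V\setminus(U\cup T)\big)_L\ \cup\ U'_L$$
is a vertex cover of $G$ of size at most $|V|-2M+M/4$.

*High case.* From each vertex of $S$, follow a route that alternates between a cube edge and a whole wire. Its $2k-1$ cube edges use the directions
$$\alpha_1,\alpha_2,\dots,\alpha_k,\alpha_{k-1},\dots,\alpha_1,$$
each taken from the current piece. The types of the pieces alternate, so these directions are defined.

Each step acts bijectively on (piece, port) pairs. So at most $(2k-1)B\le M/4$ routes take a cube edge from a bad port. Discard them.

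By (1), each remaining route passes through the levels $1,\dots,k,-k,\dots,-1$ and ends in $T$. These routes are vertex-disjoint, because the level determines the stage of the route, and distinct routes use distinct links at each stage. Their interiors avoid $S\cup T$.

Match $a_L$ to $b_R$ whenever $b$ follows $a$ on a route. Match $a_L$ to $a_R$ for each $a\notin S\cup T$ that lies on no route. This matching has size at least $|V|-2M+3M/4$.

The two bounds differ by $M/2=|V|/(8k(k+1))$. This proves (a) with $\nu_0=1-7M/(4|V|)$. ∎

## 4. Proof of Proposition 4(b)

### 4.1 Reduction to a forest

In the *forest game*, a player adaptively makes a bounded number of moves of three kinds:

- Create a root. This is a fresh piece of a chosen type.
- Create a child $p'$ of an existing piece $p$ at a chosen port $x$. This is a fresh piece of a chosen type, conditioned on $g_{p'}(x)=g_p(x)$.
- Query a piece $p$ at a port $y$, and learn $g_p(y)(1)$ and $g_p(y)(-1)$.

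Only queries reveal information, and only queries are counted.

**Lemma 9.** An algorithm making $q$ vertex queries to $G$ can be simulated with $(m+1)q$ queries in the forest game, up to total variation error $4q^4/|Z|$. The simulation is the same in the low and high cases.

*Proof.* A queried vertex lies on a wire of some link $(x,u,v)$. Depending on which half of the wire it is in, evaluating $\omega_0(x,v)$ or $\omega_1(x,u)$ identifies the link. We then evaluate the other of these two values as well. The answer to the query is determined by:

- these two values;
- the permutation $g_{p_1}(x)g_{p_0}(x)^{-1}$;
- the values $g_{p_1}(y)(\pm1)$ at the $m+1$ ports $y$ within distance one of $x$.

Call a link *known* once both of its $\omega$-values have been evaluated. Call a piece *seen* once it is an end of a known link. There are at most $q^2$ known links and $2q^2$ seen pieces. We may sample each $\omega$-value when it is first evaluated, and each piece when it is first seen.

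A first evaluation of $\omega_0(x,v)$ makes at most $q$ links $(x,u,v)$ known. Their type-0 ends are distinct, and each $u+\omega_0(x,v)$ is uniform given the past. So the probability that one of these ends was already seen is at most $2q^3/|Z|$. The same holds for $\omega_1$ and type-1 ends. Abort if this ever happens. The total probability of aborting is at most $4q^4/|Z|$.

Otherwise, every newly known link has its own previously unseen end. In the game, create that end as a child of the other end at port $x$. If the other end is also unseen, first create it as a root.

Let $\tilde g_p$ denote the game's pieces. The simulator draws the $\omega$-values itself. For each new piece it also draws a uniform permutation $\pi_p$, and uses $g_p=\pi_p\tilde g_p$.

Since $h_0$ is uniform, conditioning a piece on its value at one port only fixes its leftmost factor in terms of the others. Multiplying by $\pi_p$ makes that factor uniform again. So $g_p$ is distributed as a fresh piece, independently of the past.

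On each known link, $g_{p_1}(x)g_{p_0}(x)^{-1}=\pi_{p_1}\pi_{p_0}^{-1}$, which the simulator knows. The remaining data take $m+1$ queries in the game. ∎

### 4.2 Answering queries lazily

Give each piece $p$ of the game an *entry port* $x_p$. For a child this is the port at which it was created, and for a root it is $0^m$. Call $b_p=g_p(x_p)$ its *base*. The base of a root is uniform, and the base of a child is inherited from its parent.

For a permutation $\psi$, let $[\psi]_j$ be the lexicographically first permutation that agrees with $\psi$ on depths less than $j$.

**Lemma 10.** A piece of type $e$ with a given base $b_p$ can be generated as follows. Draw the tags and the functions $h_i$, $i\in I_e$, as before, and put $\phi^*=b_p\,\sigma(x_p)^{-1}$. If all names of $y$ agree with those of $x_p$, set $\phi(y)=\phi^*$. Otherwise, let $j$ be the least index with $\kappa_j(y)\ne\kappa_j(x_p)$, and set
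$$\phi(y)=[\phi^*]_j\prod_{i\in I_e,\ i\ge j}h_i(\kappa_{\le i}(y)).\tag{2}$$

*Proof.* In the original definition, the base is independent of the tags because $h_0$ is uniform. Condition on the tags and on all factors that appear in $\phi(x_p)=\phi^*$.

The product of those factors with index less than $j$, including $h_0$, agrees with $\phi^*$ on depths less than $j$. So it equals $[\phi^*]_j\,a_j$ for some $a_j\in\mathrm{Sym}_j$. Absorb $a_j$ into each value of $h_j$ whose argument first differs from the names of $x_p$ at index $j$. These values were not conditioned on, so they remain independent and uniform in $\mathrm{Sym}_j$. ∎

Generate all pieces in this way. We answer queries using two procedures.

**Base$(p,l)$** returns $b_p$ on depths at most $l$. It returns at once if $l=0$, if $p$ is a root, or if the same pair $(p,l)$ was requested earlier in the game. Otherwise it calls Eval$(\mathrm{parent}(p),x_p,l)$ and stores the result.

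**Eval$(p,y,l)$** returns $g_p(y)$ on depths at most $l$. If $y=x_p$, it returns Base$(p,l)$. Otherwise, let $e$ be the type of $p$. The procedure evaluates the tags with index $i\in I_e$, $i\le l$, at both $x_p$ and $y$. It then makes exactly one request:

- **(A)** If one of these names differs, with least index $j$, it requests Base$(p,j-1)$.
- **(B)** If all these names agree, $l\in I_e$, $l<k$ and $\beta_l(y)\ne\beta_l(x_p)$, it requests Base$(p,l+1)$.
- **(C)** In all other cases it requests Base$(p,l)$.

We check that this information, together with the functions $h_i$, determines the output. Let $|\lambda|\le l$. The level $\sigma(y)\lambda$ depends only on the bits $\beta_i(y)$ with $i\le l$. Its depth is less than every $i\in I_e$ with $i>l$, so the factors $h_i$ with $i>l$ fix it.

In case (A), formula (2) then needs only $\phi^*$ on depths less than $j$. The permutation $\sigma(x_p)$ preserves this set of levels and acts on it through the bits with index less than $j$. So Base$(p,j-1)$ suffices.

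In cases (B) and (C), the permutations $\phi(y)$ and $\phi^*$ agree at $\sigma(y)\lambda$. Hence
$$g_p(y)\lambda=b_p\prod_{i\in I_e,\ i\le l}s_i^{\beta_i(x_p)\oplus\beta_i(y)}\lambda.$$
The argument of $b_p$ has depth at most $l+1$ in case (B), and at most $l$ in case (C). So the requested data suffice here too.

A query of the player is answered by Eval$(p,y,1)$. It produces a single chain of Eval calls moving towards a root. Call the last argument of a call its *depth*.

The permutation $s_k$ is used only in calls of depth $k$. So if the low and high games use the same randomness, they run identically until the first such call.

### 4.3 Deep calls are rare

An *$l$-run* is a maximal sequence of consecutive Eval calls, within one chain, all of depth at least $l$. Let $R_l$ be the total number of $l$-runs in the game. Thus $R_1$ is the number of queries.

**Lemma 11.** For $1\le l<k$, we have $\mathbb ER_{l+1}\le(3/t)\,\mathbb ER_l$.

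*Proof.* Fix $l$. A *probe* of $p$ is a call Eval$(p,y,l')$ with $l'\ge l$ and $y\ne x_p$, where $p$ has type $l\bmod2$. Every probe belongs to an $l$-run. Only probes of $p$ evaluate its tag with index $l$, and they evaluate it only at $x_p$ and $y$. Let $P$ be the number of pieces that are ever probed.

*Few pieces are probed.* Just before the first probe of $p$, its tag with index $l$ is independent of the history. By Lemma 8(2), this probe has $\kappa_l(y)\ne\kappa_l(x_p)$ with conditional probability at least $1/(2t^4)$. In that event case (A) applies with $j\le l$, so the probe is the last call of its $l$-run. Each run has exactly one last call. Summing over first probes gives
$$\mathbb EP\le2t^4\,\mathbb ER_l.\tag{3}$$

*Few pieces are probed often.* Call a piece *heavy* if it receives at least $t$ probes. Since Base stores its results, at most $k$ probes of any one piece are followed by another Eval call in their chain. So at least $t-k\ge t/2$ of the $l$-runs end at each heavy piece. There are therefore at most $2R_l/t$ heavy pieces.

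*Few pieces reveal a twist early.* Call $p$ *lucky* if $x_p$ and the ports of its first $t-1$ probes contain a twist of its tag with index $l$. Condition on the history before the first probe of $p$. The player, the two procedures and all other randomness together form an algorithm with oracle access to this tag. By Lemma 8(3), $p$ is lucky with conditional probability at most $t^{-6}$. By (3), the expected number of lucky pieces is at most $2t^{-2}\,\mathbb ER_l$.

Finally, an $(l+1)$-run can begin only immediately after a call Eval$(p,y,l)$ in case (B). Then $(x_p,y)$ is a twist, so $p$ is heavy or lucky. Each piece starts at most one such run, because Base$(p,l+1)$ is stored. Therefore
$$\mathbb ER_{l+1}\le(2/t+2/t^2)\,\mathbb ER_l\le(3/t)\,\mathbb ER_l.\qquad∎$$

Now let $q\le t^{k/2-22}$. For the simulating player of Lemma 9, a call of depth $k$ occurs with probability at most
$$\mathbb ER_k\le(m+1)\,q\,(3/t)^{k-1}\le2t^{k/2-2}\,t^{-(k-1)/2}=2t^{-3/2}\le0.01.$$
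In each of the low and high cases, the simulation error is at most $4q^4/t^{20k}\le0.01$. So the two acceptance probabilities differ by at most $0.03$. This completes the proof of Proposition 4. ∎

## 5. Proof of Theorem 1

Take $C$ and $\rho_0$ from Proposition 3. Fix $a\in(0,1)$ with $\rho_0/(96a^2)\ge2C+3$. Let $t$ be the largest odd integer with $t^{22C}\le n/2$, and set
$$N=t^{22},\qquad k=\lfloor a/\sqrt\gamma\rfloor.$$

Choose $c$ sufficiently small in terms of $a$ and $C$. The condition $n^{-c}\le\gamma\le c$ then makes $n$ and $k$ as large as needed, and gives
$$t\ge n^{1/(23C)},\qquad t\ge\max(400,2k),\qquad 1/N\le\gamma.$$

Apply Proposition 3 to the graphs of Proposition 4, and put
$$d_0=\frac{1-\rho}{2}+\frac{\rho\nu_0}{6}+\frac CN\in[1/4,1].$$
With probability at least $0.99$, a low graph has $d_{\rm mon}(f_G)\le d_0$. With probability at least $0.99$, a high graph has
$$d_{\rm un}(f_G)\ge d_0+\frac{\rho}{48k(k+1)}-\frac{2C}{N}\ge d_0+3\gamma\ge(1+3\gamma)d_0.$$

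It remains to rescale the distances. On the other $n_2=n-n_1\ge n/2$ variables, take a monotone function $\psi$ of density
$$\xi=2^{-n_2}\lfloor2^{n_2}\varepsilon/d_0\rfloor.$$
A threshold on the binary value of the input will do. Let $F_G=f_G\wedge\psi$.

Replacing $f_G$ by a nearest monotone function shows that $d_{\rm mon}(F_G)\le\xi\,d_{\rm mon}(f_G)$. Restricting to each assignment with $\psi=1$ shows that $d_{\rm un}(F_G)\ge\xi\,d_{\rm un}(f_G)$. Moreover,
$$\varepsilon(1-2^{-n/4})\le\xi d_0\le\varepsilon.$$
So with probability at least $0.99$ in each case, low graphs give $d_{\rm mon}(F_G)\le\varepsilon$ and high graphs give $d_{\rm un}(F_G)>(1+\gamma)\varepsilon$.

An algorithm as in the theorem, making $Q$ queries, therefore distinguishes the two graph distributions with advantage at least $1/3-0.02$, using at most $nQ$ vertex queries. By Proposition 4(b),
$$Q>t^{k/2-22}/n\ge t^{k/4}\ge n^{k/(92C)}\ge n^{c/\sqrt\gamma}.\qquad∎$$

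## References

- [BB] A. Belovs, E. Blais. A polynomial lower bound for testing monotonicity. STOC 2016.
- [BRR] S. Behnezhad, M. Roghani, A. Rubinstein. Local computation algorithms for maximum matching: new lower bounds. arXiv:2311.09359.
- [CCCPS] M. Chen, X. Chen, H. Cui, W. Pires, J. Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558.
- [CDLNS] X. Chen, A. De, Y. Li, S. Nadimpalli, R. Servedio. Mildly exponential lower bounds on tolerant testers for monotonicity, unateness, and juntas. arXiv:2309.12513.
- [CP] X. Chen, S. Patel. New lower bounds for adaptive tolerant junta testing. arXiv:2304.10647.
- [CWX] X. Chen, E. Waingarten, J. Xie. Beyond Talagrand functions: new lower bounds for testing monotonicity and unateness. arXiv:1702.06997.
- [FLNRRS] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
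- [LW] A. Levi, E. Waingarten. Lower bounds for tolerant junta and unateness testing via rejection sampling of graphs. arXiv:1805.01074.
- [PRW] R. K. S. Pallavoor, S. Raskhodnikova, E. Waingarten. Approximating the distance to monotonicity of Boolean functions. arXiv:1911.06924.
- [T] M. Talagrand. How much are increasing sets positively correlated? Combinatorica 16, 1996.
- [TY] A. Tal, W. Yuan. Quantum advantage in tolerant junta testing. arXiv:2606.23194.
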